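\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\MM}{\mathsf{M}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\gap}{\operatorname{gap}}
\newcommand{\fn}[1]{\|#1\|_F}

\title{Approximating the Lov\'asz Theta Function in Subcubic Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a randomized algorithm that approximates the Lov\'asz theta function of any $n$-vertex graph within a factor $1+\eps$ using $n^{5/2+o(1)}\eps^{-5/2}$ arithmetic operations. The algorithm also returns the Gram matrix of an exact orthonormal representation that certifies its answer. To our knowledge, no subcubic algorithm was known, even for constant $\eps$: the best bound obtainable from earlier methods is $n^{13/4+o(1)}$ with current matrix multiplication algorithms. The proof rests on two properties of orthonormal representations. They can be balanced with respect to any vertex weights at almost no loss in value, and approximate ones can be repaired by an entrywise division. These properties reduce the problem to about $\sqrt n$ accelerated gradient steps, which we implement in almost quadratic amortized time each.
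\end{abstract}

\section{Introduction}

Let $G$ be a graph with vertex set $[n]$, and let $J$ be the all-ones matrix. We say that a symmetric matrix $C$ \emph{fits} $G$ if $C_{ij}=0$ whenever $i$ and $j$ are distinct and nonadjacent. We call $C$ a \emph{$k$-certificate} if
\begin{equation}\label{eq:certificate}
C \text{ fits } G,\qquad C_{ii}=1 \text{ for all } i,\qquad C\succeq J/k.
\end{equation}
The \emph{Lov\'asz theta function} $\vartheta=\vartheta(G)$ is the smallest $k$ for which a $k$-certificate exists. Such a certificate is the Gram matrix of an orthonormal representation of value at most $k$. The substitution $A=J+k(I-C)$ turns \eqref{eq:certificate} into the familiar eigenvalue formulation $\lambda_{\max}(A)\le k$ of \cite[Theorem 3]{Lov79}.

The theta function is one of the basic semidefinite programs (SDPs) of combinatorial optimization. It bounds the Shannon capacity \cite{Lov79} and lies between the independence number and the clique cover number (see \cite{Knu94}). It underlies algorithms for perfect graphs \cite{GLS81}, for approximate coloring \cite{KMS98}, and for semirandom planted cliques \cite{FK00}. We study how quickly it can be approximated.

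\begin{problem}[Approximating the theta function]\label{prob:main}
Given $G$ and $\eps>0$, find a number $k\le(1+\eps)\vartheta(G)$ and a $k$-certificate.
\end{problem}

For the other classical graph SDP, the relaxation of maximum cut, first-order methods are much faster than general solvers \cite{KL96,AK07}. The theta function is more difficult for two reasons. It has $\Theta(n^2)$ constraints, and small errors in those constraints can add up to a large error in the objective. Existing first-order analyses give about $n$ or more iterations, each as expensive as multiplying two $n\times n$ matrices. Their running time would therefore be cubic even if the matrix multiplication exponent $\omega$ were $2$. This leaves the following question.
\begin{center}
\emph{Can Problem~\ref{prob:main} be solved in time $n^{3-\Omega(1)}$ for every constant $\eps$?}
\end{center}

\subsection{Our results}

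We answer the question affirmatively. Throughout, time means the number of operations on a real RAM that can take square roots and draw Gaussian samples.

\begin{theorem}[Main result]\label{thm:main}
There is a randomized algorithm that, given an $n$-vertex graph $G$ and $\eps\in[n^{-2},1]$, runs in time
\[
n^{5/2+o(1)}\,\eps^{-5/2}
\]
and outputs a number $k$ together with a $k$-certificate. With high probability, $k\le(1+\eps)\vartheta(G)$.
\end{theorem}

The certificate is always valid, so $k\ge\vartheta(G)$ holds for every outcome of the random choices. Table~\ref{table:comparison} compares Theorem~\ref{thm:main} with earlier bounds.

\begin{table}[ht]
\centering
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{l l l r}
\hline
\textbf{Method} & \textbf{Runtime} & \textbf{With $\omega\le 9/4$} & \\
\hline
Interior point & $(n^{4.5}+n^{2\omega})\log^{O(1)}(1/\eps)$ & $n^{4.5}\log^{O(1)}(1/\eps)$ & \cite{HJSTZ22}\\
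Primal-dual & $n^{\omega+2}\eps^{-2}$ & $n^{4.25}\eps^{-2}$ & \cite{CCR14}\\
Smoothing & $n^{\omega+1}\eps^{-1}$ & $n^{3.25}\eps^{-1}$ & via \cite{Nes07}\\
Theorem~\ref{thm:main} & $n^{\nu+1/2}\eps^{-5/2}$ & $n^{2.5}\eps^{-2.5}$ & \textbf{This work}\\
\hline
\end{tabular}
\caption{Worst-case time to approximate $\vartheta(G)$ within a factor $1+\eps$, omitting $n^{o(1)}$ factors. We charge $n^\omega$ for a matrix exponential. The exponent $\nu$ is defined in \eqref{eq:nu}.}
\label{table:comparison}
\end{table}

\paragraph{Dependence on matrix multiplication.}
Let $\omega(\kappa)$ be the exponent of multiplying an $n\times n^\kappa$ matrix by an $n^\kappa\times n$ matrix. The running time that we prove is $n^{\nu+1/2+o(1)}\eps^{-5/2}$, where
\begin{equation}\label{eq:nu}
\nu=\max\{\omega(1/2),\ \omega-1/4\}.
\end{equation}
The recent bounds $\omega\le9/4$ \cite{Ope26} and $\omega(1/2)=2$ \cite[Corollary 1.2]{Uzn26} give $\nu=2$; see \cite{ABZ26} for proofs of both over every field. Our algorithm is subcubic without them. The older bounds $\omega<2.3714$ and $\omega(1/2)<2.05$ \cite{ADVXXZ25} give time $O(n^{2.622}\eps^{-5/2})$.

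\paragraph{Perfect graphs.}
In a perfect graph, $\vartheta(G)$ equals the independence number, and $\vartheta(\overline G)$ equals both the clique number and the chromatic number. We thus obtain the following corollary.

\begin{corollary}
The independence number, clique number, and chromatic number of an $n$-vertex perfect graph can be approximated within a factor $1+\eps$, with high probability, in time $n^{5/2+o(1)}\eps^{-5/2}$.
\end{corollary}

\subsection{Related work}

\paragraph{Algorithms for the theta function.}
The closest work is that of Chan, Chang, and Raman \cite{CCR14}. They apply the primal-dual method of \cite{AK07} and reach additive error $\eps\vartheta$ with $O(n^2\eps^{-2}\log n)$ matrix exponentials. A better bound follows from applying Nesterov's smoothing \cite{Nes07} to the eigenvalue formulation. An optimal $A$ satisfies $\fn{A-J}\le n\vartheta$, so $\widetilde O(n/\eps)$ exponentials suffice. Klein and Lu \cite{KL96} and Iyengar, Phillips, and Stein \cite{IPS11} give first-order methods for related coloring and packing programs. Ahmadi, Kothari, and Tang \cite{AKT26} recently gave an algorithm for perfect graphs based on counting walks; their aim is a combinatorial polynomial-time algorithm.

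\paragraph{General SDP solvers.}
Interior point methods \cite{JKLPS20,HJSTZ22} depend only polylogarithmically on $1/\eps$, and they continue to improve \cite{SZ26,SDP26}. However, any bound that holds for all programs with $m$ constraints is at least their input size $mn^2$. This is $\Omega(n^4)$ for the theta function when both $G$ and $\overline G$ are dense.

\paragraph{Cheaper iterations for eigenvalue optimization.}
Matrix exponentials and projections have been replaced by random estimates \cite{BBN13,dAE14} and by partial eigendecompositions \cite{dAs08,GK24}. At the accuracy we need, the guarantees of the former call for at least about $n^2$ random vectors in total. The savings of the latter depend on the spectra that the algorithm happens to meet.

\paragraph{Techniques that we use.}
Our outer loop is the multiplicative weights method \cite{AHK12}. Its oracle works in a Euclidean norm that depends on the current weights, and a structural lemma shows that some solution is small in that norm. Ovsiankin \cite[Chapter 5]{Ovs26} uses an oracle of this type for Euclidean distance feasibility, with a different norm and a different structural lemma. Our inner solver is a recursive form of accelerated gradient sliding \cite{LO16,KBBGS22}. It also uses lazy low-rank inverse maintenance as in \cite{CLS19,JKLPS20}, randomized range finding \cite{HMT11}, and rational spectral filters as in \cite{Pol09}.

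\subsection{Technical overview}

For this overview, fix $\eps$ and take $k$ slightly larger than $\vartheta$. Finding a certificate is a matrix completion problem: we want $Z=C-J/k\succeq0$ with prescribed entries on the diagonal and on the nonedges. If some solution has Frobenius norm $R$, an accelerated method reaches Frobenius error $\delta$ in about $R/\delta$ steps. The obvious estimates are $R\approx n$ and $\delta\approx1$. We improve both.

\paragraph{Balanced certificates.}
A certificate with large Frobenius norm contains many vectors that are correlated with many others. We show that these vectors admit a second representation of value $\eps k$ with much smaller inner products. This is the semidefinite analog of splitting the oversized cliques in a clique cover. It gives $R\approx n/\sqrt k$.

\paragraph{Repairing errors.}
The usual way to make an approximate solution feasible is to add a multiple of the identity, which requires a small error in operator norm. We instead take a Schur product with a geometric series. This tolerates an error of Euclidean norm about $1/\sqrt k$ in \emph{every row}. Reweighting the vertices lets us control just an average row, so we may take $\delta\approx\sqrt{n/k}$. Hence $R/\delta\approx\sqrt n$ for every $k$.

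\paragraph{Staircase penalties.}
Each step must compute the positive part of a symmetric matrix. This is cheap only if few eigenvalues are positive or nearly so, and a single penalty function does not guarantee that. We therefore use several penalties, with increasing thresholds and geometrically increasing weights. Each penalty limits the number of eigenvalues that come close to the next threshold. As a result, heavy penalties have gradients of low rank. Light penalties may have gradients of high rank, but sliding evaluates them rarely. The two effects balance when the heaviest penalty has rank about $\sqrt n$. We achieve this rank by working with $Z$ when $k\ge\sqrt n$, and with the Lagrange multipliers when $k<\sqrt n$.

\paragraph{Outline.}
Section~\ref{sec:prelim} collects background. Section~\ref{sec:reduction} derives Theorem~\ref{thm:main} from a matrix completion guarantee, Theorem~\ref{thm:completion}. Section~\ref{sec:staircase} shows how to minimize staircase penalties, and Section~\ref{sec:completion} uses this to prove Theorem~\ref{thm:completion}. Section~\ref{sec:open} lists open problems.

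\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}

We write $\|\cdot\|$ for the operator norm, $\fn{\cdot}$ for the Frobenius norm, $\langle A,B\rangle=\tr(A^\top B)$, and $A\circ B$ for the entrywise product. For a symmetric set $\Omega\subseteq[n]^2$, the map $P_\Omega$ zeroes all entries outside $\Omega$.

For symmetric $Y$, the matrix $Y_+$ is obtained by replacing the negative eigenvalues of $Y$ with zero. It is the projection of $Y$ onto the positive semidefinite cone, so $Y\mapsto Y_+$ is $1$-Lipschitz in the Frobenius norm. The function $\frac12\fn{Y_+}^2$ is convex and has gradient $Y_+$.

When $F$ is minimized over an affine space $\cA$, we write $\gap_F(X)=F(X)-\min_\cA F$. We assume that $n$ exceeds a sufficiently large constant. A time bound $n^{a+o(1)}$ means $O(n^{a+\eta})$ for every fixed $\eta>0$. ``With high probability'' means with probability $1-O(n^{-c})$ for every fixed $c$.

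\subsection{Numerical linear algebra}

The exponent $\omega(\kappa)$ is convex in $\kappa$ and does not depend on the order of the three dimensions \cite{LR83}. By \eqref{eq:nu}, the inequality $\omega(\kappa)\le\nu-1/4+\kappa/2$ holds at $\kappa=1/2$ and at $\kappa=1$, and hence in between. So, for $\sqrt n\le r\le n$, a matrix product with dimensions $n,n,O(r)$ takes time at most
\begin{equation}\label{eq:mm}
\MM(r)=n^{\nu-1/4+o(1)}\sqrt r.
\end{equation}
By the standard reductions to matrix multiplication \cite[Chapter 16]{BCS97}, time $O(\MM(r))$ also suffices to invert a matrix of order $O(r)$, to test it for positive definiteness, or to find an orthonormal basis for the span of $O(r)$ vectors in $\R^n$.

\begin{fact}[{\cite[Corollary 10.9]{HMT11}}]\label{fact:range}
There is a universal constant $c_0\ge1$ with the following property. Let $A\in\R^{n\times n}$ have singular values $\sigma_1\ge\dots\ge\sigma_n$, and let $4\le r\le n/2$. Let $\Gamma$ be an $n\times2r$ standard Gaussian matrix, and let $\Pi$ be the orthogonal projection onto the column space of $A\Gamma$. With probability at least $1-6e^{-r}$,
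\[
\|(I-\Pi)A\|\le c_0\Big(\sigma_{r+1}+\Big(\frac1r\sum_{i>r}\sigma_i^2\Big)^{1/2}\Big)\le 2c_0\min\Big\{\frac{\fn A}{\sqrt r},\ \sqrt n\,\sigma_{r+1}\Big\}.
\]
\end{fact}

When we invoke Fact~\ref{fact:range} with $r>n/2$, we simply take $\Pi=I$.

\begin{fact}\label{fact:positive}
Let $H$ be symmetric and $0<\zeta<1/2$. Using $O(\log(1/\zeta))$ matrix products, one can compute a symmetric matrix within $\zeta\fn H$ of $H_+$ in operator norm.
\end{fact}
\begin{proof}
Assume $H\ne0$. Run the Newton--Schulz iteration $S\gets(3S-S^3)/2$ from $S=H/\fn H$, and output $(H+HS)/2$. The map $x\mapsto(3x-x^3)/2$ is odd and preserves $[0,1]$. It multiplies $x$ by at least $11/8$ on $[0,1/2]$, and it multiplies $1-x$ by at most $3/4$ on $[1/2,1]$. After $O(\log(1/\zeta))$ steps, every eigenvalue that started with magnitude at least $\zeta$ is within $\zeta$ of its sign. The other eigenvalues contribute an error of at most $\zeta\fn H$.
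\end{proof}

\subsection{Accelerated gradient descent}

We use Nesterov's method \cite{Nes04} with inexact proximal steps. Its stability is well known \cite{SLB11}. We include a proof because we also need to bound the movement of the iterates.

Let $F=\phi+\psi$, where $\psi$ is convex and $\phi$ is $\sigma$-strongly convex and $L$-smooth. Put $q=\sqrt{\sigma/L}$. Starting from $X_{-1}=X_0\in\cA$, define
\begin{align*}
Y_t&=X_t+\frac{1-q}{1+q}(X_t-X_{t-1}),\\
m_t(X)&=\phi(Y_t)+\langle\nabla\phi(Y_t),X-Y_t\rangle+\frac L2\fn{X-Y_t}^2+\psi(X).
\end{align*}
We call step $t$ \emph{$\eta$-accurate} if $X_{t+1}\in\cA$ and $\gap_{m_t}(X_{t+1})\le\eta$.

\begin{lemma}\label{lem:agd}
Let $t\le T$. If steps $0,\dots,t-1$ are $\eta$-accurate, then
\begin{align}
\gap_F(X_t)+\frac L2\fn{X_t-X_{t-1}}^2&\le\frac43\big(\gap_F(X_0)+4T^2\eta\big),\label{eq:energy}\\
\gap_F(X_t)&\le\frac43\big(2e^{-qt}\gap_F(X_0)+4T^2\eta\big).\label{eq:rate}
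\end{align}
\end{lemma}
\begin{proof}
Set $\gamma=1/(4T)$, and consider any $\eta$-accurate step $t$. Since $m_t$ is $L$-strongly convex, every $U\in\cA$ satisfies
\[
m_t(X_{t+1})-\eta\le(1-\gamma)m_t(X_{t+1})+\gamma m_t(U)-\gamma(1-\gamma)\frac L2\fn{U-X_{t+1}}^2 .
\]
We also have $F\le m_t\le F+\frac{L-\sigma}2\fn{\cdot-Y_t}^2$. Therefore,
\begin{equation}\label{eq:step}
(1-\gamma)\Big(\gap_F(X_{t+1})+\frac L2\fn{U-X_{t+1}}^2\Big)\le\gap_F(U)+\frac{L-\sigma}2\fn{U-Y_t}^2+\frac\eta\gamma .
\end{equation}
Take $U=X_t$, and use $\fn{X_t-Y_t}\le\fn{X_t-X_{t-1}}$ and $(1-\gamma)^T\ge3/4$. Iterating gives \eqref{eq:energy}.

For \eqref{eq:rate}, translate so that the minimizer of $F$ on $\cA$ is $0$. Put $V_t=X_{t-1}+(X_t-X_{t-1})/q$ and $\Phi_t=\gap_F(X_t)+\frac\sigma2\fn{V_t}^2$, and take $U=(1-q)X_t$. Then
\[
U-X_{t+1}=-qV_{t+1},\qquad U-Y_t=-q\cdot\frac{qX_t+V_t}{1+q}.
\]
Convexity of the squared norm and strong convexity of $F$ give
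\begin{align*}
\frac{L-\sigma}2\fn{U-Y_t}^2&\le(1-q)\frac\sigma2\big(q\fn{X_t}^2+\fn{V_t}^2\big),\\
\gap_F(U)&\le(1-q)\Big(\gap_F(X_t)-q\frac\sigma2\fn{X_t}^2\Big).
\end{align*}
So \eqref{eq:step} implies $(1-\gamma)\Phi_{t+1}\le(1-q)\Phi_t+\eta/\gamma$. Since $\Phi_0\le2\gap_F(X_0)$, iterating gives \eqref{eq:rate}.
\end{proof}

\section{Reduction to Matrix Completion (Proof of Theorem~\ref{thm:main})}\label{sec:reduction}

In this section, we prove Theorem~\ref{thm:main} assuming the following guarantee, whose proof appears in Section~\ref{sec:completion}.

\begin{theorem}[Positive semidefinite completion]\label{thm:completion}
We are given $\Omega$, a matrix $M$, and numbers $0<\delta\le R\le n^{O(1)}\delta$. Suppose that some $Z^\star\succeq0$ satisfies $P_\Omega(Z^\star)=M$ and $\fn{Z^\star}\le R$. There are two randomized algorithms that run in time $n^{\nu+o(1)}(R/\delta+n^{1/4})$ and output symmetric matrices $Z,E$ with $P_\Omega(Z)=M$. With high probability, the following hold.
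\begin{enumerate}
\item[(a)] The output of the first satisfies $\fn E\le\delta$ and $Z+E\succeq-\delta n^{-1/4}I$.
\item[(b)] If $\tr Z^\star\le n^{1/4}R$, the output of the second satisfies $\fn E\le\delta$ and $Z+E\succeq0$.
\end{enumerate}
The time bound and the identity $P_\Omega(Z)=M$ hold for every symmetric $M$ supported on $\Omega$, even if $Z^\star$ does not exist.
\end{theorem}

\subsection{Existence of balanced certificates}

We first show that, for any vertex weights, some nearly optimal certificate has small weighted Frobenius norm.

\begin{lemma}\label{lem:balanced}
For every probability vector $p\in\R^n$ and every $h>0$, there is a $(\vartheta+h)$-certificate $C^\star$ with
\[
\sum_{i,j}\sqrt{p_ip_j}\,(C^\star_{ij})^2\le\frac nh+1 .
\]
\end{lemma}
\begin{proof}
Let $C$ be a $\vartheta$-certificate, and write it as the Gram matrix of unit vectors $u_1,\dots,u_n$. Define
\[
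\Sigma=\sum_jp_ju_ju_j^\top,\qquad \ell_i=u_i^\top\Sigma u_i=\sum_jp_jC_{ij}^2 .
\]
Call vertex $i$ \emph{heavy} if $\ell_i>1/h$, and \emph{light} otherwise. To each heavy vertex we assign the matrix $V_i=\Sigma^{1/2}u_iu_i^\top/(\ell_i\sqrt h)$. The Gram matrix $A$ of the $V_i$ satisfies
\[
A_{ij}=C_{ij}\cdot\frac{u_i^\top\Sigma u_j}{h\ell_i\ell_j},\qquad |A_{ij}|\le\frac{|C_{ij}|}{h\sqrt{\ell_i\ell_j}}\le\frac{|C_{ij}|}{\sqrt{h\ell_i}} .
\]
Thus $A$ vanishes wherever $C$ does, $A_{ii}\le1$, and $\sum_jp_jA_{ij}^2\le1/h$ for each heavy $i$. Moreover, $\fn{\Sigma^{1/2}}=1$ and $\langle V_i,\Sigma^{1/2}\rangle=1/\sqrt h$. By the Cauchy--Schwarz inequality, $A\succeq J/h$.

Let $B$ be the block-diagonal matrix that equals $C$ on the light vertices and $A$ on the heavy ones. It fits $G$, and each of its rows satisfies $\sum_jp_jB_{ij}^2\le1/h$. If the light and heavy coordinates of a vector $x$ sum to $a$ and $b$, respectively, then
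\[
x^\top Bx\ge\frac{a^2}\vartheta+\frac{b^2}h\ge\frac{(a+b)^2}{\vartheta+h}.
\]
Raising the diagonal of $B$ to $1$ therefore gives a $(\vartheta+h)$-certificate $C^\star$. Finally, $\sqrt{p_ip_j}\le(p_i+p_j)/2$, so by symmetry
\[
\sum_{i,j}\sqrt{p_ip_j}\,(C^\star_{ij})^2\le\sum_i\sum_jp_j(C^\star_{ij})^2\le\sum_i\Big(\frac1h+p_i\Big)=\frac nh+1.\qedhere
\]
\end{proof}

\subsection{Repairing an approximate certificate}

Next, we remove a positive semidefinite error $N$ at a cost that depends only on its diagonal.

\begin{lemma}\label{lem:repair}
Let $B$ fit $G$ and have nonnegative diagonal, and let $N\succeq0$ satisfy $B+N\succeq J/k$. Define
\[
v_i=\sqrt{\max\{1-kN_{ii},0\}},\qquad
C_{ij}=\begin{cases}\dfrac{v_iv_jB_{ij}}{1-kN_{ij}}&\text{if } v_iv_j>0,\\[2mm] 0&\text{otherwise.}\end{cases}
\]
Then $C$ fits $G$, $C_{ii}\le B_{ii}$ for all $i$, and $C\succeq vv^\top/k$.
\end{lemma}
\begin{proof}
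Restrict all matrices to the indices with $v_i>0$. Since $N\succeq0$, we have $|kN_{ij}|<1$ there, so $C$ is well defined. The first two claims are immediate. By the Schur product theorem, the matrix $S$ with entries
\[
S_{ij}=\frac1{1-kN_{ij}}=\sum_{m\ge0}(kN_{ij})^m
\]
is positive semidefinite. By assumption, so is $B-(J-kN)/k$. The entrywise product of these two matrices is $B\circ S-J/k$, which is therefore positive semidefinite as well. Multiplying on both sides by $\mathrm{Diag}(v)$ gives $C\succeq vv^\top/k$.
\end{proof}

\subsection{The oracle}

We now combine the two lemmas to obtain a certificate that works for an average vertex. For the rest of this section, $n^{-2}/10\le\eps\le1/10$ and $1\le k\le n$.

\begin{lemma}\label{lem:oracle}
There is an algorithm $\textsc{Oracle}(k,p)$ with the following guarantee. Given a probability vector $p$ with all $p_i\ge1/(2n)$, it runs in time $n^{\nu+1/2+o(1)}\eps^{-3/2}$ and returns a matrix $C$ that fits $G$ and a vector $v\in[0,1]^n$. If $\vartheta\le(1-\eps)k$, then with high probability
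\[
C_{ii}\le1+2\eps\ \text{ for all } i,\qquad C\succeq vv^\top/k,\qquad \sum_ip_i(1-v_i)\le\eps/8 .
\]
\end{lemma}
\begin{proof}
Let $\Omega$ consist of the diagonal and the nonadjacent pairs, and set
\[
D=\mathrm{Diag}(p_i^{1/4}),\qquad M=P_\Omega\big(D(I-J/k)D\big),\qquad R=\sqrt{\frac{2n}{\eps k}},\qquad\delta=\frac\eps{\sqrt{2k}} .
\]
We compute $Z$ and $E$ by Theorem~\ref{thm:completion}(a) if $k\ge\sqrt n$, and by Theorem~\ref{thm:completion}(b) otherwise. We then form
\[
B=D^{-1}ZD^{-1}+J/k+2\eps I,\qquad H_{ij}=(D^{-1}ED^{-1})_{ij}\cdot\frac{\sqrt{p_j}}{\sqrt{p_i}+\sqrt{p_j}},\qquad N=\frac{HH^\top}{\eps},
\]
and return the pair $(C,v)$ defined in Lemma~\ref{lem:repair}. Since $P_\Omega(Z)=M$, the matrix $B$ always fits $G$ and has diagonal $1+2\eps$.

\paragraph{Runtime.}
We have $R/\delta=2\sqrt n\,\eps^{-3/2}$, which gives the stated bound for the call to Theorem~\ref{thm:completion}. The remaining work takes time $O(\MM(n))$.

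\paragraph{Correctness.}
Suppose $\vartheta\le(1-\eps)k$. Let $C^\star$ be given by Lemma~\ref{lem:balanced} with $h=\eps k$, and put $Z^\star=D(C^\star-J/k)D$. Then $P_\Omega(Z^\star)=M$ and $0\preceq Z^\star\preceq DC^\star D$. Hence
\[
\fn{Z^\star}^2\le\frac n{\eps k}+1\le R^2,\qquad\tr Z^\star\le\sum_i\sqrt{p_i}\le\sqrt n .
\]
If $k\ge\sqrt n$, then $\delta n^{-1/4}\le\eps/\sqrt{2n}\le\eps\sqrt{p_i}$ for all $i$. If $k<\sqrt n$, then $R\ge n^{1/4}$, so the trace condition of part (b) holds. In both cases, with high probability,
\begin{equation}\label{eq:completed}
\fn E\le\delta\qquad\text{and}\qquad Z+E\succeq-\eps D^2 .
\end{equation}
Expanding $(\eps I-H)(\eps I-H)^\top\succeq0$ gives $D^{-1}ED^{-1}=H+H^\top\preceq\eps I+N$. Together with \eqref{eq:completed}, this shows that $B+N\succeq J/k$. Lemma~\ref{lem:repair} now gives the first two properties. For the third, note that $1-v_i\le1-v_i^2\le kN_{ii}$, and so
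\[
\sum_ip_i(1-v_i)\le\frac k\eps\sum_{i,j}p_iH_{ij}^2=\frac k\eps\sum_{i,j}E_{ij}^2\frac{\sqrt{p_ip_j}}{(\sqrt{p_i}+\sqrt{p_j})^2}\le\frac{k\delta^2}{4\eps}=\frac\eps8.\qedhere
\]
\end{proof}

\subsection{Full algorithm}

Algorithm~\ref{alg:certify} raises the weights of the vertices that the oracle serves poorly, and then averages the oracle's answers.

\begin{algorithm}[ht]
\caption{$\textsc{Certify}(k)$}\label{alg:certify}
\begin{algorithmic}[1]
\State $w\gets(1,\dots,1)$, \ $\tau\gets\lceil2\eps^{-1}\log_2n\rceil$
\For{$t=1,\dots,\tau$}
  \State $p_i\gets\frac{w_i}{2\|w\|_1}+\frac1{2n}$ for all $i$
  \State $(C^{(t)},v^{(t)})\gets\textsc{Oracle}(k,p)$
  \State $w_i\gets w_i\,(2-v_i^{(t)})$ for all $i$
\EndFor
\State $\bar C\gets\frac1\tau\sum_tC^{(t)}$, \ $\bar v\gets\frac1\tau\sum_tv^{(t)}$
\If{some $\bar v_i=0$} \Return \textsc{Fail} \EndIf
\State $C_{ii}\gets1$ for all $i$, \ and \ $C_{ij}\gets\bar C_{ij}/((1+6\eps)\bar v_i\bar v_j)$ for all $i\ne j$
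\If{$C-J/((1+6\eps)k)$ is positive definite} \Return $C$ \EndIf
\State \Return \textsc{Fail}
\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{lem:certify}
Any matrix returned by $\textsc{Certify}(k)$ is a $(1+6\eps)k$-certificate. If $\vartheta\le(1-\eps)k$, then with high probability it returns a matrix.
\end{lemma}
\begin{proof}
The first claim follows from the final test, since $C$ fits $G$ and has unit diagonal.

For the second, assume that every oracle call meets the guarantee of Lemma~\ref{lem:oracle}. Since $w_i/\|w\|_1\le2p_i$, each round multiplies $\|w\|_1$ by at most $1+\eps/4\le2^{\eps/2}$. Also, $2-x\ge2^{1-x}$ for $x\in[0,1]$. The final weights thus satisfy
\[
2^{\tau(1-\bar v_i)}\le w_i\le n\,2^{\tau\eps/2}\le2^{\tau\eps},
\]
so $\bar v_i\ge1-\eps$ for all $i$. By convexity, $\bar C\succeq\bar v\bar v^\top/k$. The matrix with entries $\bar C_{ij}/(\bar v_i\bar v_j)$ therefore dominates $J/k$, and its diagonal is at most $(1+2\eps)/(1-\eps)^2\le1+5\eps$. We obtain $(1+6\eps)C$ from it by strictly increasing every diagonal entry, so the final test passes.
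\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Replacing $\eps$ by $\eps/10$, it suffices to achieve the factor $1+10\eps$. We maintain numbers $a\le b$ and a $(1+6\eps)b$-certificate. Initially $a=1$, $b=n$, and the certificate is $I$. While $b>(1+\eps)a$, we run $\textsc{Certify}(k)$ with $k=\sqrt{ab}$. If it succeeds, we set $b=k$ and keep its output. Otherwise, we set $a=k$.

\paragraph{Correctness.}
By Lemma~\ref{lem:certify}, the stored certificate is always valid, and with high probability $\vartheta\ge(1-\eps)a$ throughout. The final value is then at most $(1+6\eps)(1+\eps)\vartheta/(1-\eps)\le(1+10\eps)\vartheta$.

\paragraph{Runtime.}
The search runs \textsc{Certify} $O(\log n)$ times, and each run makes $O(\eps^{-1}\log n)$ oracle calls. By Lemma~\ref{lem:oracle}, the total time is $n^{\nu+1/2+o(1)}\eps^{-5/2}$.
\end{proof}

\section{Minimizing Staircase Penalties}\label{sec:staircase}

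In this section, we develop the solver behind Theorem~\ref{thm:completion}. Let $\beta=2^{\lceil\sqrt{\log_2n}\rceil}$. Fix a spacing $\mu>0$ and a number of levels $1\le K=O(\sqrt{\log n})$. Note that $\beta=n^{o(1)}$, $(\log n)^K=n^{o(1)}$, and $\beta^K=n^{O(1)}$. For $1\le j\le K$, define
\[
a_j=\beta^j-\beta^{j-1},\qquad f_j(Y)=\frac{a_j}2\fn{(Y-j\mu I)_+}^2 .
\]
The function $f_j$ is convex and $a_j$-smooth, and $\nabla f_j(Y)=a_j(Y-j\mu I)_+$. For $0\le j\le K$ and a symmetric matrix $W$, define
\[
\Psi_j(Y)=\sum_{i=j+1}^Kf_i(Y),\qquad F_{j,W}(Y)=\frac{\beta^j}2\fn{Y-W}^2+\Psi_j(Y).
\]
We minimize over an affine space $\cA$ of symmetric matrices obtained by prescribing some of the entries. Projecting onto $\cA$ takes time $O(n^2)$.

\begin{theorem}\label{thm:staircase}
We are given $W$, a point $X_0\in\cA$, and numbers $\Delta\ge\xi>0$. Suppose that $\gap_{F_{0,W}}(X_0)\le\Delta$ and $\Psi_0(X_0)\le\Delta$, and that $\fn{X_0}/\mu$, $\Delta/\mu^2$, and $\mu^2/\xi$ are at most $n^{O(1)}$. Then, in time
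\[
n^{\nu+o(1)}\Big(\beta^{K/2}+\frac{\sqrt\Delta}{\mu n^{1/4}}+n^{1/4}\Big),
\]
we can compute $X\in\cA$ that with high probability satisfies $\gap_{F_{0,W}}(X)\le\xi$.
\end{theorem}

The proof has three parts. We first analyze a recursive accelerated method, assuming that its gradients are accurate. We then show that the points at which it needs gradients have few large eigenvalues. Finally, we use this to compute the gradients quickly.

\subsection{The recursive algorithm}

Choose an integer $T=\Theta(\sqrt\beta\log n)$ with $e^{T/\sqrt\beta}\ge6(384T^2)^K\Delta/\xi$. This is possible because the right-hand side is $n^{O(1)}$. Set
\[
q=\beta^{-1/2},\qquad\Delta_j=12^j\Delta,\qquad\xi_j=(32T^2)^{-j}\xi .
\]
Our algorithm is $\textsc{Slide}(0,W,X_0)$; see Algorithm~\ref{alg:slide}. We call $j$ the \emph{depth} of a call, and we call the points $Y_t$ its \emph{queries}.

\begin{algorithm}[ht]
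\caption{$\textsc{Slide}(j,W,X_0)$, which approximately minimizes $F_{j,W}$ over $\cA$}\label{alg:slide}
\begin{algorithmic}[1]
\If{$j=K$} \Return the projection of $W$ onto $\cA$ \EndIf
\State $X_{-1}\gets X_0$
\For{$t=0,\dots,T-1$}
  \State $Y_t\gets X_t+\frac{1-q}{1+q}(X_t-X_{t-1})$
  \State Compute a symmetric $G_t$ with $\fn{G_t-\nabla f_{j+1}(Y_t)}^2\le\xi_K$ \label{line:gradient}
  \State $W_t\gets Y_t-\beta^{-(j+1)}\big(\beta^j(Y_t-W)+G_t\big)$
  \State $X_{t+1}\gets\textsc{Slide}(j+1,W_t,X_t)$
\EndFor
\State \Return $X_T$
\end{algorithmic}
\end{algorithm}

We say that a call $\textsc{Slide}(j,W,X_0)$ is \emph{valid} if $\gap_{F_{j,W}}(X_0)\le\Delta_j$ and $\Psi_j(X_0)\le\Delta_j$. The top-level call is valid by assumption. In the next two lemmas, we assume that Line~\ref{line:gradient} has succeeded every time so far.

\begin{lemma}\label{lem:valid}
A valid call of depth $j$ makes only valid calls, and it returns a point $X$ with $\gap_{F_{j,W}}(X)\le\xi_j$. If $j<K$, its iterates satisfy
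\begin{equation}\label{eq:invariant}
\gap_{F_{j,W}}(X_t)+\frac{\beta^{j+1}}2\fn{X_t-X_{t-1}}^2\le2\Delta_j,\qquad\Psi_j(X_t)\le\Delta_{j+1}.
\end{equation}
\end{lemma}
\begin{proof}
We begin with two observations. Write $F=F_{j,W}$, and let $X^\circ$ minimize $F$ on $\cA$. Since $f_i$ is convex and $a_i$-smooth, it exceeds its linearization at $X^\circ$ by at least $\fn{\nabla f_i(X)-\nabla f_i(X^\circ)}^2/(2a_i)$ \cite[Theorem 2.1.5]{Nes04}. So every $X\in\cA$ satisfies
\[
\gap_F(X)\ge\sum_{i>j}\frac{a_i}2\fn{(X-i\mu I)_+-(X^\circ-i\mu I)_+}^2 .
\]
By the triangle inequality, this implies
\begin{equation}\label{eq:psi}
\Big|\sqrt{\Psi_j(X)}-\sqrt{\Psi_j(X^\circ)}\Big|\le\sqrt{\gap_F(X)} .
\end{equation}
Next, suppose that $m$ is $1$-strongly convex and that $m'-m$ is affine with gradient of norm at most $e$. Let $g=\gap_m(X)$, so that $X$ is within distance $\sqrt{2g}$ of the minimizer of $m$. If $U\in\cA$ is at distance $d$ from that minimizer, then $m'(X)-m'(U)\le g-d^2/2+e(\sqrt{2g}+d)$. Maximizing over $d$ gives
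\begin{equation}\label{eq:perturb}
\gap_{m'}(X)\le2\gap_m(X)+e^2 .
\end{equation}

We now argue by downward induction on $j$. For $j=K$, the call returns the exact minimizer. For $j<K$, we apply Lemma~\ref{lem:agd} with
\[
\phi=\frac{\beta^j}2\fn{\cdot-W}^2+f_{j+1},\qquad\psi=\Psi_{j+1},\qquad\sigma=\beta^j,\qquad L=\beta^{j+1},\qquad\eta=3\xi_{j+1}.
\]
The functions $m_t$ and $F_{j+1,W_t}$ differ by an affine function whose gradient has squared norm at most $\xi_K\le\xi_{j+1}$.

Suppose that steps $0,\dots,t-1$ are $\eta$-accurate. Since $\frac43\cdot4T^2\eta=\xi_j/2\le\Delta_j/2$, the first bound in \eqref{eq:invariant} follows from \eqref{eq:energy}. Applying \eqref{eq:psi} to $X_0$ and $X_t$ gives $\Psi_j(X_t)\le(2+\sqrt2)^2\Delta_j\le\Delta_{j+1}$, which is the second bound. Because $F\le m_t\le F+\frac L2\fn{\cdot-Y_t}^2$, we have
\[
\gap_{m_t}(X_t)\le\gap_F(X_t)+\frac L2\fn{X_t-Y_t}^2\le2\Delta_j .
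\]
By \eqref{eq:perturb}, $\gap_{F_{j+1,W_t}}(X_t)\le5\Delta_j$. Also $\Psi_{j+1}\le\Psi_j$, so the next recursive call is valid. By induction, it returns a point with gap at most $\xi_{j+1}$. Using \eqref{eq:perturb} again, $\gap_{m_t}(X_{t+1})\le3\xi_{j+1}$, so step $t$ is $\eta$-accurate too.

Thus all steps are $\eta$-accurate. By \eqref{eq:rate} and the choice of $T$, we conclude that $\gap_F(X_T)\le\frac83e^{-qT}\Delta_j+\xi_j/2\le\xi_j$.
\end{proof}

\subsection{Controlling the queries}

A call of depth $j\ge1$ is launched right after some query of depth $j-1$. We refer to that query as the \emph{parent} of each query of the call. Put $d_j=8\sqrt{\Delta_j/\beta^j}$.

\begin{lemma}\label{lem:queries}
Let $Y$ be a query of depth $j\ge1$ with parent $Y'$. Then
\[
\fn{Y-Y'}\le d_j\qquad\text{and}\qquad\fn{(Y-j\mu I)_+}\le d_j .
\]
Moreover, there is a number $\Lambda=n^{O(1)}\mu$, computable in advance, such that every query $Y$ satisfies $\fn Y+\sqrt n\,K\mu\le\Lambda$.
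\end{lemma}
\begin{proof}
Consider a call of depth $j\ge0$ with starting point $X_0$ and minimizer $X^\circ$. By \eqref{eq:invariant} and $\beta^j$-strong convexity, each of $\fn{Y_t-X_t}$, $\fn{X_t-X^\circ}$, and $\fn{X^\circ-X_0}$ is at most $d_j/4$. Hence $\fn{Y_t-X_0}\le3d_j/4$.

If $j\ge1$, then $X_0$ is the current iterate of the enclosing call. Applying \eqref{eq:invariant} to that call gives $\fn{X_0-Y'}\le d_j/4$ and $f_j(X_0)\le\Psi_{j-1}(X_0)\le\Delta_j$. As $a_j\ge\beta^j/2$, the latter implies $\fn{(X_0-j\mu I)_+}\le d_j/4$. Both inequalities of the lemma follow, because the positive part is $1$-Lipschitz.

Finally, every query is within $\sum_{j<K}d_j=n^{O(1)}\mu$ of the starting point of the top-level call.
\end{proof}

\subsection{Computing the gradients}

By Lemma~\ref{lem:queries}, the gradient needed at depth $j$ has low rank. However, the relevant eigenvalue gap is only $\mu/2$, which can be polynomially smaller than $\|Y\|$. The power method would therefore be too slow. We instead filter with resolvents, which each query inherits from its parent through a low-rank update. Set $r_0=n$, and for $j\ge1$ set
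\[
r_j=\min\big\{n,\ \big\lceil\max\{\sqrt n,\ (4c_0Kd_j/\mu)^2\}\big\rceil\big\}.
\]

\begin{lemma}\label{lem:gradient}
Line~\ref{line:gradient} can be implemented in time $n^{o(1)}\MM(r_j)$ per query of depth $j$, with failure probability at most $12e^{-\sqrt n}$ per query.
\end{lemma}
\begin{proof}
Let $S=\{2^i\mu:0\le i\le\lceil\log_2(\Lambda/\mu)\rceil\}$. We use the $O(K\log n)$ complex shifts
\[
z_{l,s}=(l+\tfrac12)\mu+s+s\sqrt{-1}\qquad(0\le l<K,\ s\in S).
\]
With each query $Y$ of depth $j$, we store a real symmetric \emph{proxy} $\widetilde Y$ satisfying $\|\widetilde Y-Y\|\le j\mu/(2K)$. We also store the resolvent $\cR_z=(\widetilde Y-zI)^{-1}$ for every shift $z$. It exists because $z$ is not real, and $\|\cR_z\|\le1/\operatorname{Im}z\le1/\mu$.

\paragraph{Maintaining the resolvents.}
At depth $0$, we take $\widetilde Y=Y$ and invert directly. At depth $j\ge1$, let $Y'$ be the parent of $Y$, and apply Fact~\ref{fact:range} to $D=Y-Y'$ with $r=r_j$. By Lemma~\ref{lem:queries} and the choice of $r_j$, we get $\|(I-\Pi)D\|\le\mu/(2K)$. The symmetric matrix
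\[
D-(I-\Pi)D(I-\Pi)=\Pi D+(I-\Pi)D\Pi
\]
is available in factored form $UV^\top$ with $O(r_j)$ columns. Adding it to the parent's proxy gives a proxy for $Y$ with the required error. If $\cR'_z$ is the parent's resolvent, the Woodbury identity gives
\[
\cR_z=\cR'_z-\cR'_zU\,(I+V^\top\cR'_zU)^{-1}\,V^\top\cR'_z .
\]
The inner inverse exists because both resolvents do. This takes time $O(\MM(r_j))$ per shift.

\paragraph{Finding the positive eigenspace.}
Let $H=Y-(j+1)\mu I$, so that $\fn H\le\Lambda$. We need $H_+$ to within $\sqrt{\xi_K}/\beta^K\ge n^{-O(1)}\Lambda$ in the Frobenius norm. If $r_j>n/2$, we apply Fact~\ref{fact:positive} to $H$ and are done. Otherwise, let $b=(j+\frac12)\mu$. By Lemma~\ref{lem:queries}, at most $4d_j^2/\mu^2\le r_j$ eigenvalues of $Y$ exceed $b$. For $s\in S$, consider
\[
g_s(x)=\frac54\cdot\frac{s^2}{(x-b-s)^2+s^2}=\frac{5s}4\operatorname{Im}\frac1{x-z_{j,s}} .
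\]
We have $0<g_s\le5/4$ everywhere, $g_s\le5/8$ on $(-\infty,b]$, and $g_s\ge1$ on $[b+s/2,b+s]$. Fix a small $\zeta=n^{-O(1)}$, and let $g=\sum_{s\in S}g_s^m$. For a suitable $m=O(\log n)$,
\[
g\le\zeta\ \text{ on }(-\infty,b],\qquad g\ge1\ \text{ on }[(j+1)\mu,\Lambda].
\]
In particular, $\sigma_{r_j+1}(g(Y))\le\zeta$.

For each shift, $(Y-zI)^{-1}=\sum_{i\ge0}(\cR_z(\widetilde Y-Y))^i\,\cR_z$, where $\|\cR_z(\widetilde Y-Y)\|\le1/2$. Truncate each of these series after $O(\log n)$ terms, and substitute into the formula for $g(Y)$. Taking $m$th powers amplifies small errors by at most $m2^m=n^{O(1)}$. We thus obtain a real matrix $A$ with $\|A-g(Y)\|\le\zeta$. We do not form $A$, but we can multiply it by an $n\times2r_j$ matrix in time $O(\MM(r_j)\log^3n)$. Apply Fact~\ref{fact:range} to $A$ with $r=r_j$, and let $\Pi$ now denote the resulting projection. Since $\sigma_{r_j+1}(A)\le2\zeta$,
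\begin{equation}\label{eq:filter}
\|(I-\Pi)g(Y)\|\le5c_0\sqrt n\,\zeta .
\end{equation}

\paragraph{Recovering the positive part.}
Because $g(Y)$ is at least $1$ on the range of $H_+$, we can write $H_+=g(Y)H'$ with $\fn{H'}\le\Lambda$. By \eqref{eq:filter}, the quantity $e=\fn{H_+-\Pi H_+\Pi}$ is at most $10c_0\sqrt n\,\zeta\Lambda$.

The matrix $P=(\Pi H\Pi)_+$ is the closest point to $H$ among positive semidefinite matrices whose range lies in that of $\Pi$. Comparing it with $\Pi H_+\Pi$ gives $\fn{P-H}\le\fn{H_+-H}+e$. Since $H_+$ is the projection of $H$ onto a convex set that contains $P$,
\[
\fn{P-H_+}^2\le\fn{P-H}^2-\fn{H_+-H}^2\le2\Lambda e+e^2 .
\]
Finally, write $\Pi=QQ^\top$, where $Q$ has at most $2r_j$ orthonormal columns. Then $P=Q(Q^\top HQ)_+Q^\top$, which we approximate using Fact~\ref{fact:positive} in time $O(\MM(r_j)\log n)$. For small enough $\zeta=n^{-O(1)}$, the result has the required accuracy.

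We invoked Fact~\ref{fact:range} at most twice, each time with fresh randomness and $r\ge\sqrt n$. This gives the failure probability.
\end{proof}

\subsection{Putting everything together}

\begin{proof}[Proof of Theorem~\ref{thm:staircase}]
We run $\textsc{Slide}(0,W,X_0)$ and compute gradients by Lemma~\ref{lem:gradient}.

\paragraph{Correctness.}
There are $n^{O(1)}$ queries, so with high probability no gradient computation fails. Lemma~\ref{lem:valid} then shows that the output has gap at most $\xi_0=\xi$.

\paragraph{Runtime.}
There are $T^{j+1}=n^{o(1)}\beta^{j/2}$ queries of depth $j$. Those of depth $0$ cost $n^{o(1)}\MM(n)=n^{\nu+1/4+o(1)}$ in total. For $1\le j<K$, we have $\sqrt{r_j}\le n^{o(1)}\big(n^{1/4}+\sqrt\Delta/(\mu\beta^{j/2})\big)$. By \eqref{eq:mm}, the queries of depth $j$ cost
\[
n^{o(1)}\beta^{j/2}\,\MM(r_j)\le n^{\nu+o(1)}\Big(\beta^{j/2}+\frac{\sqrt\Delta}{\mu n^{1/4}}\Big).
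\]
All other work takes time $O(n^2)$ per query. Summing over the $K$ depths completes the proof.
\end{proof}

All ranks and iteration counts are fixed in advance. So, even if the hypotheses on $X_0$ fail, the algorithm stops within the same time and returns a point of $\cA$.

\section{Positive Semidefinite Completion (Proof of Theorem~\ref{thm:completion})}\label{sec:completion}

We now apply Theorem~\ref{thm:staircase} in two ways. In both, $K$ is the least integer with $\beta^K\ge16R^2/\delta^2$, and $\zeta=\delta/(4\sqrt n)$. Then $K=O(\sqrt{\log n})$ and $\beta^{K/2}=n^{o(1)}R/\delta$. We will choose $\mu$ and $\Delta$ so that
\begin{equation}\label{eq:balance}
\frac{\sqrt\Delta}{\mu n^{1/4}}=n^{o(1)}\cdot\frac R\delta ,
\end{equation}
which makes each call to Theorem~\ref{thm:staircase} take time $n^{\nu+o(1)}(R/\delta+n^{1/4})$. The polynomial bounds required there follow from $1\le R/\delta\le n^{O(1)}$. Each use of Fact~\ref{fact:positive} below takes time $O(\MM(n)\log n)$, which is within the same budget.

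\begin{proof}[Proof of Theorem~\ref{thm:completion}(a)]
Here the variable $Y$ stands for $-Z$. Let $\cA=\{Y:P_\Omega(Y)=-M\}$ and $\mu=\delta/(Kn^{1/4})$. For $0\le l\le K$, define
\[
\Phi_l(Y)=\frac12\fn Y^2+\sum_{j=1}^lf_j(Y).
\]
All penalties vanish at $-Z^\star\in\cA$, so $\min_\cA\Phi_l\le R^2/2$.

We introduce the penalties one at a time, maintaining $Y^{(l)}\in\cA$ with $\Phi_l(Y^{(l)})\le R^2$. We start with $Y^{(0)}=-M$. Since $f_1\le\beta\Phi_0$ and $f_l\le\beta f_{l-1}$ for $l\ge2$, we have $\Phi_l(Y^{(l-1)})\le2\beta R^2$. We may therefore apply Theorem~\ref{thm:staircase} with $l$ levels and with
\[
W=0,\qquad X_0=Y^{(l-1)},\qquad\Delta=2\beta R^2,\qquad\xi=R^2/2 .
\]
These parameters satisfy \eqref{eq:balance}, and the output is a suitable $Y^{(l)}$.

Let $Z=-Y^{(K)}$ and $N=(Y^{(K)}-K\mu I)_+$. Then $P_\Omega(Z)=M$ and $Z+N\succeq-K\mu I=-\delta n^{-1/4}I$. From $f_K(Y^{(K)})\le R^2$ and $a_K\ge\beta^K/2$, we get $\fn N\le2R/\beta^{K/2}\le\delta/2$. Use Fact~\ref{fact:positive} to compute $\widetilde N$ with $\|\widetilde N-N\|\le\zeta$, and output $E=\widetilde N+\zeta I$. Then $E\succeq N$ and $\fn E\le\delta/2+2\zeta\sqrt n=\delta$.
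\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:completion}(b)]
Here $Y$ is the Lagrange multiplier of the constraint $P_\Omega(Z)=M$. Let
\[
\cA=\{Y:Y=P_\Omega(Y)\},\qquad F=F_{0,M},\qquad X_0=0,\qquad\mu=\frac{\delta^2}{16Kn^{1/4}R},\qquad\Delta=\frac{\delta^2}8 .
\]
These parameters satisfy \eqref{eq:balance}, and $\Psi_0(0)=0$. To bound the initial gap, take any $Y\in\cA$ and put $N=(Y-K\mu I)_+$. We have $\langle M,Y\rangle=\langle Z^\star,Y\rangle$ and $Y\preceq K\mu I+N$. Hence
\begin{align*}
F(0)-F(Y)&\le\langle Z^\star,Y\rangle-f_K(Y)\le K\mu\tr Z^\star+\langle Z^\star,N\rangle-\frac{a_K}2\fn N^2\\
&\le K\mu n^{1/4}R+\frac{R^2}{2a_K}\le\frac{\delta^2}{16}+\frac{\delta^2}{16}=\Delta .
\end{align*}
So $\gap_F(0)\le\Delta$. By strong convexity, the minimizer $Y^\circ$ of $F$ on $\cA$ satisfies $\fn{Y^\circ}\le\delta/2$.

The matrix $Z^\circ=\nabla\Psi_0(Y^\circ)$ is a nonnegative combination of positive parts, so $Z^\circ\succeq0$. The optimality condition $P_\Omega(\nabla F(Y^\circ))=0$ reads $P_\Omega(Z^\circ)-M=-Y^\circ$. Therefore $\fn{P_\Omega(Z^\circ)-M}\le\delta/2$.

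Run Theorem~\ref{thm:staircase} with $\xi=\zeta^2/(8\beta^{2K})$. Its output $X$ satisfies $\fn{X-Y^\circ}\le\zeta/(2\beta^K)$. Since $\nabla\Psi_0$ is $\beta^K$-Lipschitz, evaluating it at $X$ with Fact~\ref{fact:positive} gives a symmetric $\widetilde Z$ with $\fn{\widetilde Z-Z^\circ}\le\zeta$. We output
\[
E=P_\Omega(\widetilde Z+\zeta I)-M,\qquad Z=\widetilde Z+\zeta I-E .
\]
Then $P_\Omega(Z)=M$, $Z+E\succeq Z^\circ\succeq0$, and $\fn E\le\delta/2+\zeta+\zeta\sqrt n\le\delta$.
\end{proof}

\section{Open Problems and Future Work}\label{sec:open}

\paragraph{Improving the exponent.}
We do not know whether the exponent $5/2$ is optimal. Faster matrix multiplication would not lower it, since our algorithm makes about $\sqrt n$ passes over an $n\times n$ matrix. It would also be interesting to improve the dependence on $\eps$, as the smoothing bound in Table~\ref{table:comparison} is better than ours when $\eps<n^{-1/2}$.

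\paragraph{Weights and variants.}
Theorem~\ref{thm:main} concerns the unweighted theta function. With vertex weights, different parts of the graph may call for different cases of Theorem~\ref{thm:completion}, and we do not know how to combine the two. For the vector chromatic number, Lemma~\ref{lem:balanced} would have to preserve the signs of inner products.

\paragraph{Bit complexity.}
Our bound counts exact operations on real numbers. We have not analyzed the algorithm in finite precision.

\end{document}
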